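\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Exact coherent states in a linearly stable shear flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Navier--Stokes equations on the cubic three-torus, driven by a sinusoidal shear force in the lowest Fourier mode, have non-laminar steady solutions at every sufficiently large Reynolds number. The laminar flow is linearly stable at all Reynolds numbers. The solutions consist of a streak, a roll and a wave with two critical layers, and they realize the self-sustaining process known from computations and formal asymptotics. The proof is a Lyapunov--Schmidt reduction around two oblique solutions of the inviscid kernel equation, and it also gives the leading-order form of the solutions.
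\end{abstract}

\maketitle

\section{Introduction}

A parallel flow can be stable to small disturbances at every Reynolds number and still become turbulent. The classical example is plane Couette flow, whose stability was proved in \cite{Romanov}. The accepted explanation is that the Navier--Stokes equations have further steady or traveling solutions, which do not branch off from the laminar one as the Reynolds number increases. These are called exact coherent states. They were first computed in \cite{Nagata}, and have since been found numerically in many shear flows; see the survey \cite{KUV}.

The mechanism behind them was described in \cite{Waleffe}. A weak streamwise roll displaces the shear and creates a streak, the streak supports a neutral wave, and the Reynolds stress of the wave drives the roll. For small viscosity $\nu$ this loop is the vortex--wave interaction of \cite{HallSmith,HallSherwin}, in which the wave has amplitude $\nu^{7/6}$ outside a critical layer of width $\nu^{1/3}$. That theory agrees well with computations \cite{WGW}, but it is formal, and its limit equations are solved numerically.

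Rigorous work has mostly gone in the opposite direction, by showing that disturbances smaller than some power of $\nu$ decay \cite{BGM,CWZ,LWZ}. Secondary flows have been constructed where the laminar flow loses stability, beginning with \cite{Yud65}. Even then, the direction of the bifurcation is often known only from numerics \cite{BDG}. The stability of steady flows and the creation of secondary regimes are both among the problems listed in \cite{Yud03}. We know of no proof that coherent states exist for a parallel flow which is linearly stable at every Reynolds number.

The simplest setting for this question is the Kolmogorov flow, with profile $\sin y$, on a torus whose horizontal periods do not exceed $2\pi$. In two dimensions this flow is linearly stable for every viscosity \cite{MS}, and by a theorem of Marchioro \cite{Marchioro} it attracts all solutions of zero mean. In three dimensions it remains linearly stable, but both turbulence and additional steady states have been observed numerically \cite{VG}.

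Our starting point is an idea from the theory of water waves. The waves in \cite{EEW,AV} also perturb parallel flows with a sinusoidal profile, for which the linearized problem is a Helmholtz equation. Aasen and Varholm \cite{AV} enlarge its kernel by turning the kernel equation into the problem of finding lattice points on a circle, and both papers obtain bimodal waves from kernels with two modes. For the Kolmogorov flow the inviscid kernel equation is again the equation of a circle. This degeneracy was used in \cite{CEW} to construct steady planar Euler flows.

Here we use two horizontal lattice points on that circle, and direct the force so that their difference is perpendicular to the flow. Neither mode can sustain a viscous solution alone, but together they drive a roll. Such pairs of oblique waves have a long history in formal stability theory \cite{BL,GC,WLC}. We prove that the resulting streak acts on the pair with the sign needed to overcome viscous damping. This gives our main result, Theorem~\ref{thm:main}: \emph{on the cubic torus, the Kolmogorov flow directed along a horizontal diagonal coexists with a non-laminar steady solution for every sufficiently small viscosity.} In particular, Marchioro's theorem does not extend to three dimensions, even for linearly stable parallel flows.

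The theorem also covers slightly smaller tori, where the inviscid kernel is absent, but on each of these it gives only an interval of viscosities. It does not cover Couette flow, pipe flow, or a force parallel to an edge of the cube.

In Section~\ref{sec:gov} we set up the problem and verify linear stability. Section~\ref{sec:ker} describes the kernel and reduces the problem to one scalar equation, which is solved in Section~\ref{sec:bif}. The required facts about the critical layer are proved in Appendix~\ref{app}.

\section{The governing equations}\label{sec:gov}

Let $\kappa\ge1$, and use Cartesian coordinates $(X_1,y,X_3)$. All functions are $2\pi/\kappa$-periodic in $X_1$ and $X_3$, and $2\pi$-periodic in $y$. The cubic torus corresponds to $\kappa=1$. The streamwise and spanwise coordinates are
\[
x=\frac{X_1+X_3}{\sqrt2},\qquad z=\frac{X_3-X_1}{\sqrt2},
\]
and the components of a vector always refer to the basis $e_x,e_y,e_z$. We consider solutions of zero mean of
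\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+\nu\sin y\,e_x,\qquad \dv u=0.
\end{equation}
The laminar solution is $U=\sin y\,e_x$, and $1/\nu$ is its Reynolds number.

With $\alpha\coloneqq\kappa/\sqrt2$, a periodic function has the expansion
\[
f=\sum_{j\equiv l\ (\mathrm{mod}\ 2)}f_{jl}(y)\,e^{i\alpha(jx+lz)}.
\]
On the mode $(j,l)$ we write $k\coloneqq\alpha(j^2+l^2)^{1/2}$, $\nabla=(i\alpha j,\partial_y,i\alpha l)$ and $\Delta=\partial_y^2-k^2$. Integrals without limits are over $\T=\R/2\pi\Z$, and $\nm{\cdot}_p$ is the norm of $L^p(\T)$.

\subsection{The linearized problem}
Set
\[
\cL w\coloneqq\sin y\,\partial_xw+w_2\cos y\,e_x-\nu\Delta w.
\]
Suppose that a single mode satisfies $\cL w+\nabla p=F$ and $\dv w=0$, and write $v=w_2$. Taking the divergence gives
\begin{equation}\label{pressure}
\Delta p=\dv F-2i\alpha j\cos y\,v.
\end{equation}
Applying $\Delta$ to the second component then gives the Orr--Sommerfeld equation
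\begin{equation}\label{OS}
\begin{gathered}
i\alpha j\sin y\,(\Delta+1)v-\nu\Delta^2v=g(F),\\
g(F)\coloneqq\Delta F_2-\partial_y\dv F=-k^2F_2-i\alpha(jF_1+lF_3)'.
\end{gathered}
\end{equation}
The next fact is well known \cite{MS,VG}. We give the short proof for our direction of forcing.

\begin{proposition}[Linear stability]\label{prop:stab}
For all $\kappa\ge1$ and $\nu>0$, every eigenvalue $\lambda$ of the linearization of \eqref{NS} at $U$ satisfies $\re\lambda\le-\nu$.
\end{proposition}

\begin{proof}
Consider one mode of an eigenfunction, so that $F=-\lambda w$, and suppose that $\re\lambda>-\nu$. If $(j,l)=(0,0)$, then $v=0$ by incompressibility and the zero mean. Otherwise $k\ge1$ and $g(F)=-\lambda\Delta v$. Multiply \eqref{OS} by the conjugate of $(\Delta+1)v$, integrate, and take real parts. This yields
\[
\sum_{n\in\Z}(\re\lambda+\nu m_n)\,m_n(m_n-1)|\hat v(n)|^2=0,\qquad m_n=n^2+k^2\ge1.
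\]
Hence $(\Delta+1)v=0$, and \eqref{OS} becomes $(\lambda+\nu)v=0$. So $v=0$ in both cases. The energy identity now reads $\re\lambda\nm{w}_2^2=-\nu\nm{\nabla w}_2^2\le-\nu\nm{w}_2^2$, which forces $w=0$.
\end{proof}

The linearization is sectorial with compact resolvent. By the principle of linearized stability \cite[Theorem 5.1.1]{Henry}, $U$ is therefore asymptotically stable for every $\nu>0$.

\subsection{Streaks, rolls and waves}
We call a real vector field \emph{symmetric} if
\begin{align*}
u(-x,-y,z)&=(-u_1,-u_2,u_3)(x,y,z),\\
u(x,y,-z)&=(u_1,u_2,-u_3)(x,y,z).
\end{align*}
Both symmetries preserve \eqref{NS} and the periods. We seek a symmetric steady solution
\[
u=U+Se_x+R+w.
\]
The \emph{streak} $S$ and the \emph{roll} $R=(0,R_2,R_3)$ are independent of $x$, while the \emph{wave} $w$ contains only modes with $j\ne0$. Both $R$ and $w$ are divergence free. Symmetric fields have zero mean. Moreover, $S$ and $R_2$ are odd in $y$, so they vanish wherever $\sin y$ does.

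Let a bar denote the part with $j=0$, let $F^\perp=(0,F_2,F_3)$, and let $\mathbb P$ be the Leray projection. Writing $\cB(u,u')\coloneqq u\cdot\nabla u'+u'\cdot\nabla u$, the steady problem becomes
\begin{subequations}
\begin{gather}
\nu\Delta R=\mathbb P\big(\overline{w\cdot\nabla w}^{\perp}+R\cdot\nabla R\big),\label{roll}\\
\nu\Delta S=R_2\cos y+\overline{w\cdot\nabla w_1}+R\cdot\nabla S,\label{streak}\\
\cL w+\nabla p+\cB(Se_x+R,w)+w\cdot\nabla w-\overline{w\cdot\nabla w}=0.\label{wave}
\end{gather}
\end{subequations}

\subsection{Parameters and norms}
From now on we assume that $\nu$ is small and that
\begin{equation}\label{range}
1\le\kappa\le1+\nu^{9/10}.
\end{equation}
Define
\begin{equation}\label{param}
h\coloneqq(\nu/\alpha)^{1/3},\qquad \delta\coloneqq\kappa^2-1+h^3,\qquad \rho(y)\coloneqq(\sin^2y+h^2)^{1/2}.
\end{equation}
Then $h^3\le\delta\le h^{8/3}$. The symbols $\lesssim$ and $\asymp$ hide absolute constants, and $\lessapprox$ also hides a fixed power of $\log(1/h)$. All limits are taken as $\nu\to0$, uniformly under \eqref{range}. We will often use that
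\[
\int\rho^{-1}\lessapprox1,\qquad \int\rho^{-n}\lesssim h^{1-n}\quad(n\ge2).
\]

The norms $|f|_p\coloneqq\sum_{j,l}\nm{f_{jl}}_p$ satisfy H\"older's inequality. Waves, rolls and streaks will belong to the Banach spaces defined by the conditions above and the norms
\begin{gather*}
\nm{w}_W\coloneqq|w|_2+h|\nabla w|_2+h^{-1/2}|w_2|_\infty+|\sin y\,\partial_xw|_2,\\
\nm{R}_R\coloneqq|R|_2+h^{1/2}|\nabla R|_2,\qquad \nm{S}_S\coloneqq|\Delta S|_2.
\end{gather*}
The Sobolev and Hardy inequalities in $y$, applied to each mode, give
\begin{equation}\label{sob}
\begin{gathered}
|w|_\infty\lesssim h^{-1/2}\nm{w}_W,\qquad |R|_\infty\lesssim|\nabla R|_2\le h^{-1/2}\nm{R}_R,\\
|\nabla S|_\infty+|S/\sin y|_\infty+|\partial_zS/\sin y|_2\lesssim\nm{S}_S.
\end{gathered}
\end{equation}
Consequently,
\begin{equation}\label{bil}
\begin{aligned}
|w\cdot\nabla w'|_2&\lesssim h^{-3/2}\nm{w}_W\nm{w'}_W,\\
|\cB(R,w)|_2&\lesssim h^{-3/2}\nm{R}_R\nm{w}_W,\\
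|\cB(Se_x,w)|_2&\lesssim\nm{S}_S\nm{w}_W.
\end{aligned}
\end{equation}

\begin{lemma}[Mean flow]\label{lem:mean}
If $\nm{w}_W\le h^4$, then \eqref{roll}--\eqref{streak} have a solution $R=R(w)$, $S=S(w)$. It vanishes for $w=0$, and
\begin{multline*}
h^3\nm{R(w)-R(w')}_R+h^6\nm{S(w)-S(w')}_S\\
\lesssim(\nm{w}_W+\nm{w'}_W)\nm{w-w'}_W.
\end{multline*}
\end{lemma}

\begin{proof}
On a tensor $\tau$ independent of $x$, the operator $\Delta^{-1}\mathbb P\dv$ is a Fourier multiplier of size $O((n^2+l^2)^{-1/2})$, where $n$ is the frequency in $y$ and $(n,l)\neq(0,0)$. This is square summable in $n$, uniformly in $l$. Therefore
\[
\nm{\Delta^{-1}\mathbb P(\dv\tau)^\perp}_R\lesssim|\tau|_1+h^{1/2}|\tau|_2,
\]
and \eqref{sob} gives
\begin{equation}\label{rollbil}
\begin{aligned}
\nm{\Delta^{-1}\mathbb P\,\overline{w\cdot\nabla w'}^\perp}_R&\lesssim\nm{w}_W\nm{w'}_W,\\
\nm{\Delta^{-1}\mathbb P(R\cdot\nabla R')}_R&\lesssim\nm{R}_R\nm{R'}_R.
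\end{aligned}
\end{equation}
Since $\nu\asymp h^3$, equation \eqref{roll} defines a contraction on a ball of radius $O(h^5)$, with constant $O(h^2)$. Subtracting the equations for $w$ and $w'$ gives the estimate for $R$.

Equation \eqref{streak} is linear in $S$, and its right-hand side is odd in $y$. As $|R\cdot\nabla S|_2\lesssim\nm{R}_R\nm{S}_S$, it is solved by a Neumann series, and
\[
\nm{S}_S\lesssim h^{-3}\big(\nm{R}_R+h^{-3/2}\nm{w}_W^2\big)\lesssim h^2.
\]
The same bounds, applied to the difference of two equations, give the estimate for $S$.
\end{proof}

\section{The kernel and dimensional reduction}\label{sec:ker}

If $\nu=0$, $F=0$ and $j\ne0$, then a smooth solution of \eqref{OS} satisfies $(\Delta+1)v=0$. For $v=e^{i\kappa(n_1X_1+n_3X_3)+iny}$, where $j=n_1+n_3$, this is the \emph{kernel equation}
\[
\kappa^2(n_1^2+n_3^2)+n^2=1.
\]
It has no solutions with $j\ne0$ when $\kappa>1$. When $\kappa=1$, it has the four solutions given by $n=0$ and $n_1^2+n_3^2=1$. These are the modes with $|j|=|l|=1$, which we call \emph{critical} for every $\kappa$. All other modes with $j\ne0$ have $k^2\ge2$. The symmetries single out the bimodal combination
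\[
\varphi\coloneqq\sin\alpha x\cos\alpha z=\tfrac12(\sin\kappa X_1+\sin\kappa X_3).
\]

\subsection{The approximate kernel}
The inviscid horizontal velocity that accompanies $\varphi$ is singular where $\sin y=0$. To regularize it, introduce
\[
A_{jl}\coloneqq ij\sin y-h^3\Delta
\]
and the classical critical-layer profile
\[
G(\sigma)\coloneqq\int_0^\infty e^{-i\sigma\tau-\tau^3/3}\,d\tau,\qquad
\Gamma(y)\coloneqq\frac1hG\Big(\frac{\sin y}{h}\Big),\qquad Z\coloneqq\Gamma\cos y.
\]
Note that $\Gamma(-y)$ is the complex conjugate of $\Gamma(y)$, and that $\Gamma(\pi-y)=\Gamma(y)$. By Lemma~\ref{lem:Gamma},
\begin{equation}\label{Gamma}
\begin{gathered}
|\Gamma^{(n)}|\lesssim\rho^{-n-1}\quad(n=0,1,2),\qquad \int\Gamma\to2\pi,\qquad \int i\Gamma\sin y\to2\pi,\\
|A_{11}\Gamma-1|+|A_{11}Z-\cos y|\lesssim h^3/\rho.
\end{gathered}
\end{equation}

Our approximate kernel function is the symmetric, divergence-free field
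\[
\Phi\coloneqq\big(\re(iZe^{i\alpha x})\cos\alpha z,\ 2\alpha\varphi,\ \re(Ze^{i\alpha x})\sin\alpha z\big).
\]
Substitution, using $2\alpha^2=\kappa^2$ and $\nu=\alpha h^3$, shows that
\begin{equation}\label{resid}
\cL\Phi+\nabla(\cos y\cos\alpha x\cos\alpha z)=re_y+T,
\end{equation}
where, with $E\coloneqq\alpha(A_{11}Z-\cos y)$,
\begin{align*}
r&=\big((\kappa^2-1)\sin y\cos\alpha x+\kappa^4h^3\sin\alpha x\big)\cos\alpha z,\\
T&=\big(\re(iEe^{i\alpha x})\cos\alpha z,\ 0,\ \re(Ee^{i\alpha x})\sin\alpha z\big).
\end{align*}
The field $T$ is horizontal and divergence free.

The horizontal components of $\Phi$ are $O(\rho^{-1})$, its vertical component is bounded, and $\partial_y\Phi=O(\rho^{-2})$. Together with \eqref{sob} and \eqref{Gamma}, this gives
\begin{equation}\label{Phi}
\begin{gathered}
\nm{\Phi}_W\lesssim h^{-1/2},\qquad |r|_2\lesssim\delta,\qquad |T|_2\lesssim h^{5/2},\\
|\Phi\cdot\nabla\Phi|_2\lesssim h^{-3/2},\qquad |\cB(Se_x,\Phi)|_2\lesssim\nm{S}_S.
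\end{gathered}
\end{equation}

\subsection{Inverting the linear operator}
For one mode with $j\neq0$, let
\[
\nm{f}_*^2\coloneqq\int\rho|f|^2+h^3\nm{\nabla f}_2^2,
\]
and denote the dual norm by $\nm{\cdot}_{-*}$. Directly from the definitions,
\begin{equation}\label{dual}
\begin{gathered}
\nm{f}_2+h\nm{\nabla f}_2\lesssim h^{-1/2}\nm{f}_*,\qquad \nm{g(F)}_{-*}\lesssim h^{-3/2}k\nm{F}_2,\\
\nm{f}_{-*}\le h^{-1/2}\nm{f}_2,\qquad \nm{f}_{-*}\lessapprox\nm{f}_\infty.
\end{gathered}
\end{equation}
The operator $A=A_{jl}\colon H^1\to H^{-1}$ is invertible by the Lax--Milgram lemma. The following bounds are of a familiar type; compare \cite{LWZ}.

\begin{lemma}[Scalar estimates]\label{lem:scalar}
Uniformly in $j\ne0$ and $l$,
\[
\nm{f}_*\lesssim\nm{Af}_{-*},\qquad \nm{j\sin y\,f}_2\lesssim\nm{Af}_2+\nm{f}_2.
\]
\end{lemma}

\begin{proof}
Put $N=\nm{Af}_{-*}$. The real part of the inner product $\langle Af,f\rangle$ gives $h^3\nm{\nabla f}_2^2\le N\nm{f}_*$. The function $\chi=\sin y/\rho$ satisfies $|\chi|\le1$ and $|\chi'|\le1/h$, so $\nm{\chi f}_*\lesssim\nm{f}_*$. The imaginary part of $\langle Af,\chi f\rangle$ therefore gives
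\[
\int\frac{\sin^2y}{\rho}|f|^2\lesssim N\nm{f}_*+h^2\nm{f'}_2\nm{f}_2\lesssim N\nm{f}_*+N^{1/2}\nm{f}_*^{3/2}.
\]
We have $\rho\le2\sin^2y/\rho$ outside two intervals of length $O(h)$, on which $\rho\asymp h$. Comparing $f$ on these intervals with its translate by $4h$ yields
\[
\int\rho|f|^2\lesssim\int\frac{\sin^2y}{\rho}|f|^2+h^3\nm{f'}_2^2.
\]
These three inequalities prove the first estimate.

The imaginary part of $\langle Af,j\sin y\,f\rangle$ gives
\[
\nm{j\sin y\,f}_2^2\le\nm{Af}_2\nm{j\sin y\,f}_2+h^3|j|\nm{f'}_2\nm{f}_2.
\]
The last term is $\lesssim h^3\nm{\nabla f}_2^2\le\nm{Af}_2\nm{f}_2$, which proves the second.
\end{proof}

The projection onto the cokernel will be approximated by the functional
\[
\Theta(F)\coloneqq\frac{2}{i\pi}\int\Gamma\,g(F_{11}),
\]
where $g$ is taken on the mode $(1,1)$. It is normalized so that
\[
c_h\coloneqq\Theta(\varphi e_y)=\frac{\kappa^2}{2\pi}\int\Gamma\to1.
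\]
Let $W_0$ be the space of waves $q$ such that $\int(q_2)_{jl}=0$ for every critical mode.

\begin{proposition}[Linear problem]\label{prop:lin}
Let $F$ be symmetric, with $\overline F=0$ and $|F|_2<\infty$. There are unique $q\in W_0$ and $\mu\in\R$ such that
\begin{equation}\label{bordered}
\cL q+\nabla p=F-\mu\varphi e_y
\end{equation}
for some $p$. They satisfy
\[
\nm{q}_W\lessapprox h^{-2}|F|_2,\qquad |c_h\mu-\Theta(F)|\lessapprox h^{1/2}|F|_2.
\]
If $F$ is horizontal and divergence free, then $\mu=0$ and $\nm{q}_W\lesssim h^{-1}|F|_2$.
\end{proposition}

\begin{proof}
We solve $\cL q+\nabla p=F-me_y$, $\dv q=0$, on each mode separately. On a critical mode, $m\in\mathbb C$ is unknown and $v=q_2$ is required to have zero mean. On the other modes, $m=0$. Each of these problems is Fredholm of index zero, so it suffices to prove a priori estimates.

Put $\Omega=(\Delta+1)v$. Every frequency $n$ present in $v$ satisfies $n^2+k^2\ge2$, whence $\nm{\Delta v}_2\le2\nm{\Omega}_2$. Equation \eqref{OS} takes the form
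\begin{equation}\label{Omega}
\alpha(A\Omega+h^3\Delta v)=g(F)+k^2m.
\end{equation}
By \eqref{dual} we have $\nm{h^3\Delta v}_{-*}\lesssim h^2\nm{\Omega}_*$. Lemma~\ref{lem:scalar} lets us absorb this term, and so
\begin{equation}\label{Omega2}
\nm{\Omega}_*\lesssim\nm{A\Omega}_{-*}\lessapprox h^{-3/2}k\nm{F}_2+|m|.
\end{equation}

On a critical mode we may take $j=1$, after conjugating if necessary. Since $\int\Omega=0$, we have $\int\Gamma A\Omega=\int\Omega(A\Gamma-1)$. Multiplying \eqref{Omega} by $\Gamma$ and using \eqref{Gamma} gives
\[
\Big|\kappa^2m\int\Gamma+\int\Gamma g(F)\Big|\lesssim h^{5/2}\nm{\Omega}_2\lessapprox h^{1/2}\nm{F}_2+h^2|m|.
\]
As $|\int\Gamma g(F)|\lesssim h^{-3/2}\nm{F}_2$, it follows that
\begin{equation}\label{m}
|m|\lesssim h^{-3/2}\nm{F}_2,\qquad \Big|\kappa^2m\int\Gamma+\int\Gamma g(F)\Big|\lessapprox h^{1/2}\nm{F}_2.
\end{equation}
Thus the term $|m|$ in \eqref{Omega2} can be dropped on every mode.

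Next, $v(y_0)=\int K(y_0-y)\Omega(y)\,dy$, where the Fourier coefficients of $K$ are $O((n^2+k^2)^{-1})$. On critical modes the coefficient with $n=0$ is omitted. Hence $\nm{K}_\infty\lesssim1/k$. The function $\psi=A^{-1}K(y_0-\cdot)$ then satisfies $\nm{\psi}_*\lessapprox1/k$, and $v(y_0)=\int\psi A\Omega$. Therefore
\begin{equation}\label{vinf}
\nm{v}_\infty\lessapprox h^{-3/2}\nm{F}_2.
\end{equation}

The component of $q$ along $(j,0,l)$ is $iv'/k$. Both this component and $v$, together with their gradients, have $L^2$ norm $\lesssim\nm{\Omega}_2/k\lessapprox h^{-2}\nm{F}_2$. The equation for the component $\zeta$ along $(l,0,-j)$ does not contain the pressure. It reads
\[
\alpha A\zeta=\frac{\alpha}{k}(lF_1-jF_3-l\cos y\,v).
\]
By Lemma~\ref{lem:scalar}, \eqref{dual} and \eqref{vinf},
\[
\nm{\zeta}_2+h\nm{\nabla\zeta}_2\lessapprox h^{-1}\nm{F}_2+h^{-1/2}\nm{v}_\infty\lessapprox h^{-2}\nm{F}_2.
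\]
Finally, \eqref{pressure} gives $\nm{\nabla p}_2\lesssim\nm{F}_2+\nm{v}_2$. The equation for $q$ then bounds $\nm{Aq}_2$, and Lemma~\ref{lem:scalar} yields
\[
\nm{j\sin y\,q}_2\lesssim\nm{F}_2+|m|+\nm{q}_2.
\]
Summing over the modes proves the bound on $\nm{q}_W$.

By uniqueness, the solution is real and symmetric. The four terms containing $m$ therefore add up to $\mu\varphi e_y$ with $\mu$ real, and $m=\mu/(4i)$ on the mode $(1,1)$. The estimate for $\mu$ now follows from \eqref{m}. If $F$ is horizontal and divergence free, then $g(F)=0$. The solution then has $v=0$ and $m=0$, and only the equation for $\zeta$ remains.
\end{proof}

\subsection{Lyapunov--Schmidt reduction}
Fix a compact interval $I\subset(0,\infty)$, which will be specified in the proof of Theorem~\ref{thm:main}. For $t\in I$ we make the ansatz
\begin{equation}\label{ansatz}
w=a\Phi+q,\qquad a\coloneqq(t\delta h^7)^{1/2},\qquad q\in W_0.
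\end{equation}
Since $\delta\ge h^3$, we have
\begin{equation}\label{a}
a\lesssim\delta h^2.
\end{equation}
With $R=R(w)$ and $S=S(w)$ as in Lemma~\ref{lem:mean}, define
\begin{equation}\label{F}
\mathcal F(q,t)\coloneqq a\,re_y+\cB(Se_x+R,w)+w\cdot\nabla w-\overline{w\cdot\nabla w}.
\end{equation}
By \eqref{resid}, equation \eqref{wave} is the case $\mu=0$ of
\begin{equation}\label{aux}
\cL q+\nabla p=-aT-\mathcal F(q,t)-\mu\varphi e_y.
\end{equation}

\begin{lemma}[Lyapunov--Schmidt]\label{lem:LS}
For small $\nu$, equation \eqref{aux} has a solution $(q,\mu)\in W_0\times\R$ which is continuous in $t\in I$. It satisfies
\begin{equation}\label{sizes}
\nm{q}_W\lessapprox a\delta h^{-2},\qquad \nm{R}_R\lesssim\delta h^3,\qquad \nm{S}_S\lesssim\delta,
\end{equation}
and, uniformly in $t$,
\begin{equation}\label{reduced}
c_h\mu=-\Theta(\mathcal F(q,t))+o(a\delta).
\end{equation}
\end{lemma}

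\begin{proof}
We work in the ball $\nm{q}_W\le(\delta h^7)^{1/2}$, whose radius is comparable to $a$. In this ball,
\[
\nm{w}_W\lesssim ah^{-1/2}\asymp\delta^{1/2}h^3=o(h^4).
\]
Lemma~\ref{lem:mean} thus applies and gives the last two bounds in \eqref{sizes}. By \eqref{bil} and \eqref{Phi},
\[
|\cB(Se_x,w)|_2\lesssim a\delta,\qquad |\cB(R,w)|_2\lesssim a\delta h,\qquad |w\cdot\nabla w|_2\lesssim a^2h^{-2}.
\]
Hence $|\mathcal F|_2\lesssim a\delta$, by \eqref{a}.

Suppose that $q$ is changed by an amount of norm $d$. Then $S$ changes by $O(ah^{-13/2}d)$ and $R$ by $O(ah^{-7/2}d)$. Their contributions to the change in $\mathcal F$, measured in $|\cdot|_2$, are
\[
O(a^2h^{-13/2}d)=O(\delta h^{1/2}d)\quad\text{and}\quad O(a^2h^{-11/2}d)=O(\delta h^{3/2}d).
\]
The explicit occurrences of $w$ in \eqref{F} contribute $O((\delta+\delta h^{3/2}+ah^{-2})d)$. So $\mathcal F$ has Lipschitz constant $O(\delta)$.

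Now map $q$ to the solution of \eqref{bordered} with $F=-aT-\mathcal F(q,t)$. By the last part of Proposition~\ref{prop:lin}, the term $aT$ contributes nothing to $\mu$, and it contributes $O(ah^{3/2})=O(a\delta h^{-2})$ to the solution. The image therefore has norm $\lessapprox a\delta h^{-2}$, and the map has Lipschitz constant $\lessapprox\delta h^{-2}\le h^{2/3}$. It is thus a contraction of the ball, depending continuously on $t$. Formula \eqref{reduced} follows from the same proposition.
\end{proof}

\section{Bimodal solutions}\label{sec:bif}

It remains to find a zero of $\mu$. We first compute the roll and streak generated by $a\Phi$. Set
\[
c_0\coloneqq\int_\R|G|^2\,d\sigma,\qquad b_n\coloneqq\frac{2c_0}{\pi}\frac{n}{(4n^2+2)^2},
\]
and
\[
V_0\coloneqq2\sum_{n\ge1}b_n\sin2ny,\qquad
s_0\coloneqq-\sum_{n\ge1}\sum_\pm b_n\frac{\sin((2n\pm1)y)}{(2n\pm1)^2+2}.
\]
Since $\int\sin(ny)/\sin y=2\pi$ for positive odd $n$, we have
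\begin{equation}\label{gamma}
\gamma\coloneqq-\frac1{2\pi}\int\frac{s_0}{\sin y}=\sum_{n\ge1}\sum_\pm\frac{b_n}{(2n\pm1)^2+2}>0.
\end{equation}
This sign is what allows the wave to sustain itself. Let $\mathcal H$ be the space of odd functions $s\in H^3(\T)$ with $s(\pi-y)=s(y)$.

\begin{lemma}[Leading mean flow]\label{lem:lead}
There are functions $V_h\to V_0$ in $H^2(\T)$ and $s_h\to s_0$ in $\mathcal H$, independent of $t$, such that the solution in Lemma~\ref{lem:LS} satisfies
\begin{align*}
|R_2-t\delta\nu V_h\cos2\alpha z|_2&\lessapprox\delta^2h^{3/2},\\
\nm{S-t\delta s_h\cos2\alpha z}_S&\lessapprox\delta^2h^{-3/2}.
\end{align*}
\end{lemma}

\begin{proof}
Let $N=\overline{\Phi\cdot\nabla\Phi}^\perp$, and define $R^0$ and $S^0$ by
\[
\nu\Delta R^0=a^2\mathbb PN,\qquad \nu\Delta S^0=R^0_2\cos y.
\]
Subtract these from \eqref{roll} and \eqref{streak}. By \eqref{bil}, \eqref{rollbil} and \eqref{sizes},
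\begin{align*}
\nm{R-R^0}_R&\lesssim h^{-3}\big(ah^{-1/2}\nm{q}_W+\delta^2h^6\big)\lessapprox\delta^2h^{3/2},\\
\nm{S-S^0}_S&\lesssim h^{-3}\big(\nm{R-R^0}_R+\delta h^{9/2}+\delta^2h^3\big)\lessapprox\delta^2h^{-3/2}.
\end{align*}

The stress $\overline{\Phi_2^2}$ is independent of $y$, while
\[
\overline{\Phi_2\Phi_3}=-\frac\alpha2\im Z\,\sin2\alpha z,\qquad \overline{\Phi_3^2}=\frac12|Z|^2\sin^2\alpha z.
\]
It follows that
\begin{align*}
\Delta(\mathbb PN)_2&=\partial_z^2N_2-\partial_y\partial_zN_3\\
&=\alpha^2\big(-(|Z|^2)'+(\partial_y^2+4\alpha^2)\im Z\big)\cos2\alpha z.
\end{align*}
Thus $R^0_2=t\delta\nu V_h\cos2\alpha z$ and $S^0=t\delta s_h\cos2\alpha z$, where
\begin{align*}
(\partial_y^2-4\alpha^2)^2V_h&=-(h|Z|^2)'+(\partial_y^2+4\alpha^2)\im(hZ),\\
(\partial_y^2-4\alpha^2)s_h&=V_h\cos y.
\end{align*}
The function $V_h$ is odd and $\pi$-periodic, so $s_h\in\mathcal H$.

We have $4\alpha^2\to2$, and $hZ\to0$ in $L^2$. The substitution $\sigma=\sin y/h$ shows that $h|Z|^2$ converges weakly, as a measure, to point masses of size $c_0$ at $0$ and $\pi$. Measures embed compactly in $H^{-1}(\T)$, and hence
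\[
h|Z|^2\to\frac{c_0}{\pi}\Big(1+2\sum_{n\ge1}\cos2ny\Big)\quad\text{in }H^{-1}.
\]
Solving the two equations by Fourier series gives $V_h\to V_0$ in $H^2$ and $s_h\to s_0$ in $H^4$.
\end{proof}

\begin{lemma}[Reduced equation]\label{lem:red}
Uniformly for $t\in I$,
\[
\mu=a\delta\big(\gamma t-1+o(1)\big).
\]
\end{lemma}

\begin{proof}
By \eqref{reduced}, we must apply $\Theta$ to each term in \eqref{F}. Two terms contribute at leading order. The first is the damping. By \eqref{Gamma},
\begin{equation}\label{damp}
\Theta(a\,re_y)=\frac{a\kappa^2}{2\pi}\int\Gamma\big(i(\kappa^2-1)\sin y+\kappa^4h^3\big)=a\delta(1+o(1)).
\end{equation}
The second is the action of $S^0=t\delta s_h\cos2\alpha z$ on $a\Phi$. For any function $s(y)$, the product formulas for sine and cosine give
\[
\cB(s\cos2\alpha z\,e_x,\Phi)_{11}=\frac\alpha8\big(-3sZ-2is',\ 2\alpha s,\ -sZ\big).
\]
Hence $\Theta(\cB(s\cos2\alpha z\,e_x,\Phi))=\frac{i\alpha^2}{2\pi}J_h(s)$, where
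\begin{equation}\label{J}
J_h(s)\coloneqq\int\Gamma\big(s''+\kappa^2s-2i(sZ)'\big).
\end{equation}
Lemma~\ref{lem:J} and \eqref{gamma} show that $J_h(s_h)\to4\pi i\gamma$. Since $\alpha^2\to1/2$,
\begin{equation}\label{drive}
\Theta(\cB(S^0e_x,a\Phi))=-a\delta(\gamma t+o(1)).
\end{equation}

We claim that every other term is $\lessapprox a\delta\cdot\delta h^{-5/2}$. This suffices, because $h^{1/2}\le\delta h^{-5/2}\le h^{1/6}$. Integration by parts and \eqref{Gamma} give
\begin{equation}\label{T1}
|\Theta(F)|\lesssim\int\rho^{-2}|F_{11}|\lesssim\min\big\{h^{-3/2}\nm{F_{11}}_2,\ h^{-1}\nm{F_{11}}_\infty\big\}.
\end{equation}
If $\dv u=0$, we can write $u\cdot\nabla u'$ in divergence form and integrate by parts once more, obtaining
\begin{equation}\label{T2}
|\Theta(u\cdot\nabla u')|\lesssim\int\rho^{-2}|(u\otimes u')_{11}|+\int\rho^{-3}|(u_2u')_{11}|.
\end{equation}

\emph{Wave and wave.} By \eqref{T2}, any two waves satisfy
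\[
|\Theta(w\cdot\nabla w')|\lesssim h^{-2}|w|_2|w'|_2+h^{-5/2}|w_2|_\infty|w'|_2\lesssim h^{-2}\nm{w}_W\nm{w'}_W.
\]
Neither $\Phi\cdot\nabla\Phi$ nor $\overline{w\cdot\nabla w}$ contains the mode $(1,1)$. By \eqref{a} and \eqref{sizes}, the remaining products contribute
\[
\lesssim ah^{-5/2}\nm{q}_W\lessapprox a^2\delta h^{-9/2}\lesssim a\delta^2h^{-5/2}.
\]

\emph{Streak and $q$.} By \eqref{T2} and the bound $|S/\rho|_\infty\lesssim\delta$,
\[
|\Theta(\cB(Se_x,q))|\lesssim\delta\big(h^{-1/2}|q|_2+h^{-1}|q_2|_\infty\big)\lessapprox a\delta^2h^{-5/2}.
\]

\emph{Roll and $q$.} By \eqref{T1} and \eqref{bil},
\[
|\Theta(\cB(R,q))|\lesssim h^{-3}\nm{R}_R\nm{q}_W\lessapprox a\delta^2h^{-2}.
\]

\emph{Roll and $\Phi$.} Only the modes $(0,l)$ with $l\in\{0,2\}$ interact with $\Phi$ to produce the mode $(1,1)$. For these, incompressibility and oddness give $|(R_2)_{0l}(y)|\lesssim\rho(y)|R|_\infty$. Thus, pointwise in $y$,
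\[
|\cB(R,\Phi)_{11}|\lesssim\rho^{-1}|R|_\infty+|R_{00}'|+|R_{02}'|.
\]
By \eqref{sob}, the right-hand side has $L^2$ norm $\lesssim h^{-1}\nm{R}_R\lesssim\delta h^2$. So $|\Theta(\cB(R,a\Phi))|\lesssim a\delta h^{1/2}$.

\emph{Streak correction and $\Phi$.} Let $\tilde S=S-S^0$. Again only $l\in\{0,2\}$ matters, and so \eqref{sob} gives $\nm{\cB(\tilde Se_x,\Phi)_{11}}_\infty\lesssim\nm{\tilde S}_S$. By \eqref{T1} and Lemma~\ref{lem:lead},
\[
|\Theta(\cB(\tilde Se_x,a\Phi))|\lessapprox a\delta^2h^{-5/2}.
\]

This proves the claim. The lemma follows from \eqref{reduced}, \eqref{damp} and \eqref{drive}.
\end{proof}

\begin{theorem}[Coherent states]\label{thm:main}
There is $\nu_0>0$ such that, whenever
\[
0<\nu\le\nu_0\qquad\text{and}\qquad1\le\kappa\le1+\nu^{9/10},
\]
equation \eqref{NS} has a smooth steady solution $u=U+Se_x+R+w$ of zero mean, different from the linearly stable flow $U$. With $h$ and $\delta$ as in \eqref{param}, it satisfies
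\begin{align*}
S&=\frac\delta\gamma\big(s_0(y)\cos2\alpha z+o(1)\big)&&\text{in }H^2,\\
R_2&=\frac{\delta\nu}\gamma\big(V_0(y)\cos2\alpha z+o(1)\big)&&\text{in }L^2,\\
w_2&=\Big(\frac{\delta h^7}{2\gamma}\Big)^{1/2}\big(\sin\kappa X_1+\sin\kappa X_3+o(1)\big)&&\text{in }L^\infty
\end{align*}
as $\nu\to0$, uniformly in $\kappa$.
\end{theorem}

\begin{proof}
Take $I=[1/(2\gamma),2/\gamma]$. For small $\nu$, Lemma~\ref{lem:red} shows that the continuous real function $t\mapsto\mu$ has opposite signs at the endpoints of $I$. It therefore has a zero, and every zero satisfies $t=1/\gamma+o(1)$.

At such a zero, \eqref{roll}--\eqref{wave} hold. So $u$ is a steady weak solution in $H^1\cap L^\infty$, and it is smooth by elliptic regularity for the Stokes system. The formulas for $S$ and $R_2$ follow from Lemma~\ref{lem:lead}. The formula for $w_2$ follows from \eqref{ansatz} and the bound $|q_2|_\infty\le h^{1/2}\nm{q}_W=o(a)$. In particular, $u\ne U$.
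\end{proof}

\subsection{Properties of the solutions}

\begin{remark}[Loss of global stability]
On the cubic torus the theorem applies for every $\nu\le\nu_0$, with $\delta=\sqrt2\,\nu$. The bounds \eqref{sizes} give $\nm{u-U}_{H^1}\lesssim\nu$. Thus $U$ is asymptotically stable, but its basin of attraction omits a point at distance $O(\nu)$. For fixed $1<\kappa<1+\nu_0^{9/10}$, the theorem gives coherent states for $(\kappa-1)^{10/9}\le\nu\le\nu_0$. We do not know whether these persist for smaller viscosities.
\end{remark}

\begin{remark}[Scaling]
The streak, the roll and the vertical velocity of the wave have sizes $\delta$, $\delta\nu$ and $\delta^{1/2}\nu^{7/6}$. The horizontal velocity of the wave reaches size $a/h\asymp\delta^{1/2}\nu^{5/6}$ in layers of width $\nu^{1/3}$ around $y=0$ and $y=\pi$. These are the scales predicted in \cite{HallSmith,HallSherwin}, here for a streak of small amplitude $\delta$.
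\end{remark}

\begin{remark}[Both modes are needed]
Suppose that a steady solution is independent of $X_3$. Its components in the $(X_1,y)$-plane are then laminar by Marchioro's theorem. The third component solves a linear advection--diffusion equation, which has only one solution of zero mean. Hence $u=U$, and the same holds with $X_1$ in place of $X_3$. Unlike the bimodal water waves of \cite{EEW,AV}, our solutions therefore have no unimodal companions.
\end{remark}

\appendix
\section{The critical layer}\label{app}

\begin{lemma}[The function $\Gamma$]\label{lem:Gamma}
The relations \eqref{Gamma} hold, and $\int\Gamma^2\to0$. Moreover, $\Gamma^{(n)}\to(-i\csc y)^{(n)}$ wherever $\sin y\ne0$, for $n=0,1,2$.
\end{lemma}

\begin{proof}
Integration by parts in the definition of $G$ gives $i\sigma G-G''=1$ and
\[
G^{(n)}(\sigma)=\Big(\frac1{i\sigma}\Big)^{(n)}+O(|\sigma|^{-n-2})\qquad\text{as }|\sigma|\to\infty.
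\]
This proves the bounds and pointwise limits for $\Gamma^{(n)}$. Dominated convergence then gives $\int i\Gamma\sin y\to2\pi$. With $\sigma=\sin y/h$, we compute
\begin{align*}
A_{11}\Gamma&=1+h^2(\sigma^2G''+\sigma G'+\kappa^2G),\\
A_{11}Z&=\cos y\,A_{11}\Gamma+h^3(2\Gamma'\sin y+\Gamma\cos y),
\end{align*}
and both errors are $O(h^3/\rho)$.

The function $\re G$ is the Fourier transform of $\frac12e^{-|\tau|^3/3}$, so $\int_\R\re G=\pi$. The function $G$ is the Fourier transform of a function supported on a half-line, so $\int_\R G^2=0$ by Plancherel's theorem. We now split $1=\cos y+(1-\cos y)$ on $(-\pi/2,\pi/2)$, substitute in the first part, and use dominated convergence in the second. This gives
\[
\frac12\int\Gamma=\int_{|\sigma|<1/h}\re G\,d\sigma+\int_{-\pi/2}^{\pi/2}(1-\cos y)\re\Gamma\,dy\to\pi,
\]
and
\begin{align*}
\frac12\int\Gamma^2&=-\frac1h\int_{|\sigma|>1/h}G^2\,d\sigma+\int_{-\pi/2}^{\pi/2}(1-\cos y)\Gamma^2\,dy\\
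&\to2-\int_{-\pi/2}^{\pi/2}\frac{dy}{1+\cos y}=0.\qedhere
\end{align*}
\end{proof}

\begin{lemma}[Action of a streak]\label{lem:J}
If $s_h\to s$ in $\mathcal H$, then the functional \eqref{J} satisfies
\[
J_h(s_h)\to-2i\int\frac{s}{\sin y}.
\]
\end{lemma}

\begin{proof}
For $s\in\mathcal H$ put $m=(s\cos y)'$. Since $Z=\Gamma\cos y$, two integrations by parts give
\begin{equation}\label{J2}
J_h(s)=\int\Gamma(s''+\kappa^2s)-i\int m\Gamma^2.
\end{equation}
The function $s''+\kappa^2s\in H^1$ is odd, and $m\in H^2$ is even and $\pi$-periodic. Hence
\[
|s''+\kappa^2s|\lesssim|\sin y|^{1/2}\nm{s}_{H^3},\qquad |m-m(0)|\lesssim|\sin y|^{3/2}\nm{s}_{H^3}.
\]
Together with Lemma~\ref{lem:Gamma}, this shows that the functionals $J_h$ are uniformly bounded on $\mathcal H$. The claimed limit is also a bounded functional. It therefore suffices to treat the fixed functions $s=\sin^{2n+1}y$, $n\ge0$, whose span is dense in $\mathcal H$.

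For $s=\sin y$ we have $m=1-2\sin^2y$. Then \eqref{J2} gives $J_h(s)\to-4\pi i$, as required. For $n\ge1$, write
\[
J_h(s)=\int s\,(\Gamma''+\kappa^2\Gamma+2i\Gamma'Z).
\]
The integrand is uniformly bounded, and it converges almost everywhere to
\[
-is\big((\csc y)''+\csc y+2(\csc y)'\cot y\big)=-2is\csc y.\qedhere
\]
\end{proof}

\end{document}
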